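\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\re}{Re}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ga}{\mathfrak{a}}
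\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\me}{\tilde\alpha}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\fun}{\longrightarrow}

\title[Fourier decay and the minimal exponent]{Decay of non-archimedean Fourier transforms and the minimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Fourier transform of the image of Haar measure under a polynomial $f$ over a $p$-adic field. The strong monodromy conjecture predicts that its rate of decay is at least the minimal exponent $\me$ of $f$. We prove that the rate is at least $\frac23\me$, for every $f$ in any number of variables and over every $p$-adic field, and we give a bound that is uniform in $p$. Consequently Igusa's zeta functions have no nontrivial pole with real part greater than $-\frac23\me$. The main tool is a sharp lower bound for the codimension of a smooth family of arcs through a critical arc. For general members of a product of two ideals we obtain the full rate $\me$.
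\end{abstract}

\subjclass[2020]{Primary 11S40; Secondary 11L07, 14E18, 14F10}
\keywords{Fourier transform, Igusa zeta function, minimal exponent, arc spaces}

\maketitle

\tableofcontents

\section{Introduction}

The integration theory of Hrushovski and Kazhdan \cite{HK} comes with a Fourier transform for definable functions and distributions on a valued field; a detailed account is given in \cite{Yin}. One of its products is a non-archimedean version of a theorem of Bernstein \cite{Ber}: for a polynomial $f$, and in large residue characteristic, the Fourier transform of $\abs{f}$ is locally constant off a proper subvariety (\cite[Corollary~11.10]{HK}, \cite[\S5]{Yin}). Over the real and complex numbers Bernstein's method also has a quantitative side. It attaches to $f$ a polynomial $b_f(s)$ whose roots control the poles of the distribution $\abs{f}^s$ and the decay of the Fourier transform
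\[
E_{\varphi}(\lambda) = \int \varphi(x)\, \psi(\lambda f(x))\, dx .
\]
That argument is an integration by parts and has no meaning over a $p$-adic field. In this paper we prove that $b_f$ controls the decay there as well, up to a universal factor in the exponent.

The relevant number is the minimal exponent $\me$, the negative of the largest root of $b_f(s)/(s+1)$. When it is at most $1$ it is the log canonical threshold. It exceeds $1$ exactly when the hypersurface has rational singularities \cite{Sai93}, and for a singularity in $n$ variables it can be as large as $n/2$. Igusa's strong monodromy conjecture (see \cite{Den}) predicts that
\begin{equation}\label{eq:conj}
E_{\varphi}(\lambda) \ll \abs{\lambda}^{-\me + \epsilon},
\end{equation}
and Cluckers and Nguyen \cite{CN} ask for this estimate uniformly in $p$.

For $\me \leq 1$ the estimate goes back to Igusa \cite{Igu}, and the uniformity is due to Cluckers, Musta\c{t}\u{a}, and Nguyen \cite{CMN}. For $\me > 1$ these works give the exponent $1$. Cluckers and Musta\c{t}\u{a} \cite{CM} obtain the exponent $\lct((f) + J^2)$, where $J$ is the Jacobian ideal. They show that it is at most $\me$ and that it exceeds $1$ for rational singularities. There are also estimates in terms of the degree and the dimension of the singular locus \cite{Ngu}; see the survey \cite{Clu}. The strong monodromy conjecture itself has been proved for special classes of polynomials, such as plane curves \cite{Loe} and hyperplane arrangements \cite{DY, Wu}, and for poles of order at least $n-1$ \cite{Est}. We know of no published estimate, valid for all $f$, whose exponent is shown to grow with $\me$.

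Our main result is such an estimate. For every polynomial $f$ over every $p$-adic field we have (Theorem~\ref{thm:decay})
\[
E_{\varphi}(\lambda) \ll \abs{\lambda}^{-\frac23 \me} (\log \abs{\lambda})^{n-1}.
\]
If $f$ has integer coefficients then there is one constant $C$ such that, for all primes $p$ and all $m \geq 2$ (Theorem~\ref{thm:uniform}),
\[
\Big| p^{-mn} \sum_{x \bmod p^m} e^{2\pi i f(x)/p^m} \Big| \leq C m^{n-1} p^{-\lfloor 2m/3 \rfloor \me}.
\]
In both statements $\me$ is the least minimal exponent at the critical points in question. It follows that two thirds of the strip which the strong monodromy conjecture predicts to be free of nontrivial poles is indeed free of them, at every prime (Theorem~\ref{thm:poles}).

The proof has three steps.
\begin{enumerate}[{Step} 1.]
\item On a ball of radius $\abs{\lambda}^{-1/3}$ the phase is quadratic, so the integral over the ball is a Gauss sum. This bounds $E_{\varphi}(\lambda)$ by the integral of a positive function over the set where the gradient of $f$ is at most $\abs{\lambda}^{-2/3}$. The function is built from the minors of the Hessian.

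\item By Musta\c{t}\u{a}'s theorem \cite{Mus}, a family of arcs on which $f$ vanishes to order $M$ has codimension at least $M \lct(f)$. We show that the codimension is at least $M \me$ if the family is smooth at an arc along which the gradient also vanishes to order $M$ (Theorem~\ref{thm:arcs} and Corollary~\ref{cor:jets}). For this we pull back the Hodge filtration modulo derivatives, and evaluate along the critical arc, where derivatives make no contribution.

\item We apply Step 2 to the arcs attached to a divisor, after enlarging the family in the directions where the Hessian is large. The result is an inequality between the log discrepancy of the divisor and its orders on the Jacobian ideal and on the minors of the Hessian (Proposition~\ref{prop:hessian}). It is what is needed to estimate the integral of Step 1. Its simplest case is the inequality $\me \leq \lct(J)$.
\end{enumerate}

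The sections are arranged as follows. Section~\ref{sec:prelim} fixes notation and lists the properties of the minimal exponent that we use. Steps 2 and 3 are carried out in Section~\ref{sec:arcs}. Step 1 and the two estimates above are in Section~\ref{sec:char}. In Section~\ref{sec:dist} we draw the consequences for the distribution $\abs{f}^s$ and for congruences. In Section~\ref{sec:general} we prove \eqref{eq:conj} in full for a general member of a product of two ideals. Two lemmas of a standard kind are deferred to the last section.

We emphasize that \eqref{eq:conj} is not proved here for arbitrary $f$. The factor $\frac23$ is lost in Step 1, and Remark~\ref{rem:loss} explains why the method as it stands cannot recover it.

Step 1 is a form of the classical $p$-adic stationary phase formula; compare \cite{D-F}. When the family in Step 2 is a linear box, the inequality there is the weighted upper bound for the minimal exponent of Chen, Dirks, and Musta\c{t}\u{a} \cite{CDM}. The point of Step 2 is that the family may be arbitrarily curved. The description of the Hodge filtration on which its proof rests is due to Saito and to Musta\c{t}\u{a} and Popa \cite{MP19}. Over $\C$, the relation between $\me$ and the poles of $\abs{f}^s$ has been determined exactly in \cite{DLY}.

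\section{Preliminaries}\label{sec:prelim}

\begin{defn}
Let $f$ be a nonconstant regular function on an irreducible smooth complex variety $X$, and let $P \in X$. Let $b(s)$ be the local Bernstein--Sato polynomial of $f - f(P)$ at $P$. The \emph{minimal exponent} $\me_P(f)$ is the negative of the largest root of $b(s)/(s+1)$. It is a positive rational number if $P$ is a critical point of $f$, and is $\infty$ otherwise.
\end{defn}

For a reduced divisor $Z$ on $X$ we write $F_k(Z) \subseteq \omega_X(*Z)$ for the Hodge filtration. It is indexed so that
\begin{equation}\label{eq:FP}
F_{-1}(Z) = 0 \quad \text{and} \quad F_k(Z) \subseteq \omega_X((k+1)Z) \text{ for } k \geq 0;
\end{equation}
see \cite{Sai93, MP19}. The following theorem collects what we need about $\me$. The first item is clear from the definition, and the others may be found in \cite{MP20}. The third and the fourth are originally due to Saito \cite{Sai94, Sai16}.

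\begin{thm}\label{thm:facts}
Let $f$, $X$, $P$ be as above.
\begin{enumerate}
\item We have $\me_Q(f) \geq \me_P(f)$ for all $Q$ in a Zariski neighborhood of $P$ in the fiber $f^{-1}(f(P))$. The function $Q \mapsto \me_Q(f)$ takes finitely many values on $X$.
\item If $X_0 \subseteq X$ is a smooth hypersurface through $P$ on which $f$ is not constant then $\me_P(f|_{X_0}) \leq \me_P(f)$.
\item If $g$ is a nonconstant function on another smooth variety then $\me_{(P,Q)}(f(x) + g(y)) = \me_P(f) + \me_Q(g)$.
\item Suppose that $f(P) = 0$ and $\me_P(f) \geq k+1$ for an integer $k \geq 0$. Then, near $P$, the divisor $Z$ of $f$ is reduced and $F_k(Z) = \omega_X((k+1)Z)$.
\end{enumerate}
\end{thm}

\begin{nota}
For a polynomial $f$ in $n$ variables, $J$ is the ideal generated by its partial derivatives, $H$ is its Hessian matrix, and $I_j$ is the ideal generated by the $j \times j$ minors of $H$. We set $I_0 = (1)$.

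A \emph{divisor over $\A^n$} is a prime divisor $E$ on a smooth variety $Y$ with a birational morphism $\pi : Y \fun \A^n$. Its \emph{center} is the closure of $\pi(E)$. Its \emph{log discrepancy} $A(E)$ is $1$ plus the order of the Jacobian of $\pi$ along $E$. For a nonzero ideal $\ga$ vanishing at $P$, the threshold $\lct_P(\ga)$ is the infimum of $A(E)/\ord_E \ga$ over the divisors whose center contains $P$. The infimum is unchanged if the center is required to be $\{P\}$.
\end{nota}

\begin{defn}
A \emph{family of arcs} is a morphism $\Phi : S \times \A^1 \fun \A^n$, where $S$ is a smooth complex variety. We write $\Phi_z(t)$ for $\Phi(z,t)$ and think of $\Phi_z$ as an arc at $t = 0$.

The \emph{tangent module} of $\Phi$ at $z_0 \in S$ is the $\C[[t]]$-submodule $T \subseteq \C[[t]]^n$ generated by the derivatives of $\Phi_z$ along the tangent vectors of $S$ at $z_0$. The \emph{codimension} of $\Phi$ at $z_0$ is
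\[
c(\Phi, z_0) = \dim_{\C} \C[[t]]^n / T,
\]
which may be infinite.
\end{defn}

\begin{lem}\label{lem:family}
Let $E$ be a divisor over $\A^n$, let $e \geq 1$ be an integer, and let $\ga_1, \ldots, \ga_l$ be nonzero ideals. Then there is a family of arcs $\Phi$ such that the points $\Phi_z(0)$ form a dense subset of the center of $E$ and, for every $z$,
\[
\ord_{\Phi_z} \ga_i = e \ord_E \ga_i \quad \text{and} \quad c(\Phi, z) = e A(E).
\]
\end{lem}
\begin{proof}
Choose an affine open subset $V \subseteq Y$ meeting $E$, with \'etale coordinates $y_1, \ldots, y_n$ such that $y_1$ defines $E$. After shrinking $V$, each $\ga_i \OO_V$ and the Jacobian ideal of $\pi$ are generated by powers of $y_1$. Let $S = \mathbb{G}_m \times (E \cap V)$. For $z = (u, Q) \in S$ there is a unique formal arc in $V$ through $Q$ with coordinates
\[
(u t^e, y_2(Q), \ldots, y_n(Q)),
\]
and its coefficients are regular functions of $z$. Compose it with $\pi$. The determinant of the derivatives with respect to $u, y_2, \ldots, y_n$ has order $e + e(A(E) - 1) = eA(E)$. Now truncate at a power of $t$ that exceeds all the orders in the statement.
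\end{proof}

\begin{conv}
The letter $K$ denotes a non-archimedean local field, with valuation ring $\OO$, uniformizer $\varpi$, and residue field of $q$ elements. The absolute value satisfies $\abs{\varpi} = q^{-1}$, the Haar measure gives $\OO^n$ volume $1$, and $\psi$ is an additive character that is trivial on $\OO$ but not on $\varpi^{-1}\OO$. For an ideal $\ga$ with chosen generators $g_i$ we set $\abs{\ga(x)} = \max_i \abs{g_i(x)}$.

If $K$ has characteristic $0$ then we fix an embedding $K \subseteq \C$. The minimal exponent of $f \in K[x]$ at a point of $K^n$ does not depend on it.
\end{conv}

\section{Families of arcs through a critical arc}\label{sec:arcs}

We allow the function to vary with the parameter $t$ of the arcs. This will let us turn an approximately critical arc into an exactly critical one.

\begin{thm}\label{thm:arcs}
Let $F \in \C[x_1, \ldots, x_n, t]$ and suppose that $f = F(-,0)$ is not zero. Let $\Phi$ be a family of arcs, $z_0 \in S$, $\gamma = \Phi_{z_0}$, and $M \geq 1$. Suppose that
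\begin{enumerate}[(a)]
\item $F(\Phi_z(t), t) \equiv 0 \bmod t^M$ for every $z \in S$,
\item $F$ and all $\partial F/\partial x_i$ vanish identically along $(\gamma(t), t)$.
\end{enumerate}
Then
\[
c(\Phi, z_0) \geq M \, \me_{\gamma(0)}(f).
\]
\end{thm}
\begin{proof}
Put $c = c(\Phi, z_0)$, $P = \gamma(0)$, and $\alpha = \me_P(f)$. By (b), $\alpha$ is finite. We may assume that $c$ is finite. Then the tangent module is free of rank $n$ and, by Nakayama's lemma, $n$ tangent vectors at $z_0$ yield a basis of it. Replace $S$ by a smooth subvariety through $z_0$ that is tangent to these vectors. So we may assume that $S$ is irreducible of dimension $n$, with \'etale coordinates $z$, and that $\det(\partial \Phi/\partial z)(z_0, t)$ has order $c$ in $t$.

The argument below involves two small losses, which we remove by taking a high power and ramifying. Let $N$ be an integer with $N \alpha \geq 1$, and set
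\[
k + 1 = \lfloor N\alpha \rfloor, \quad d = nN + 1, \quad X = (\A^n)^N \times \A^1, \quad W = S^N \times \A^1 .
\]
Define a function $G$ on $X$ and a morphism $\Psi : W \fun X$ by
\begin{align*}
G(x^{(1)}, \ldots, x^{(N)}, t) &= \sum_{i=1}^N F(x^{(i)}, t^N), \\
\Psi(z^{(1)}, \ldots, z^{(N)}, t) &= \big(\Phi_{z^{(1)}}(t^N), \ldots, \Phi_{z^{(N)}}(t^N), t\big).
\end{align*}
Let $L \subseteq W$ be the line $\{(z_0, \ldots, z_0)\} \times \A^1$ and $w_0$ its point $t = 0$. The Jacobian determinant $\Delta$ of $\Psi$ satisfies
\begin{equation}\label{eq:jac}
\ord_t (\Delta|_L) = N^2 c .
\end{equation}
In particular $\Psi$ is \'etale at a general point of $L$. By (a) we may write
\begin{equation}\label{eq:g}
G \circ \Psi = t^{NM - 1} g,
\end{equation}
where $g$ is a nonzero regular function on $W$ that is divisible by $t$. By (b) and the chain rule, $g$ and its derivatives in the $z$-directions vanish on $L$. Hence so does $\partial g/\partial t$.

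The restriction of $G$ to $t = 0$ is $\sum_i f(x^{(i)})$. By Theorem~\ref{thm:facts}(2) and (3), the minimal exponent of $G$ at $\Psi(w_0)$ is at least $N\alpha \geq k+1$. Replace $X$ by a neighborhood of $\Psi(w_0)$ and $W$ by its preimage. By Theorem~\ref{thm:facts}(4), we may then assume that the divisor $Z$ of $G$ is reduced and that
\[
\sigma = G^{-k-1} \, dx \wedge dt
\]
is a section of $F_k(Z)$. Let $Z' = \Psi^{-1}(Z)_{\mathrm{red}}$, which is the reduced divisor of $g$.

Choose log resolutions $\mu : Y \fun X$ of $Z$ and $\mu' : Y' \fun W$ of $Z'$, both isomorphisms over the complement of the divisor, such that $\Psi$ lifts to a morphism $\tilde\Psi : Y' \fun Y$. Let $E$ and $E'$ be the reduced total transforms. Lemma~\ref{lem:hodge} provides surjections
\[
\varepsilon : F_k(Z) \fun R^k\mu_* \Omega^{d-k}_Y(\log E), \qquad
\varepsilon' : F_k(Z') \fun R^k\mu'_* \Omega^{d-k}_{Y'}(\log E').
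\]
Logarithmic forms pull back to logarithmic forms under $\tilde\Psi$. So $\tilde\Psi^* \varepsilon(\sigma)$ is a section of the target of $\varepsilon'$ on all of $W$, including the hypersurface $t = 0$. Near $w_0$, choose a section $\sigma'$ of $F_k(Z')$ with
\[
\varepsilon'(\sigma') = \tilde\Psi^* \varepsilon(\sigma).
\]
By \eqref{eq:FP} and \eqref{eq:g} we have
\[
\sigma' = h\, g^{-k-1} \, dz \wedge dt \quad \text{and} \quad \Psi^* \sigma = \Delta \, t^{-(NM-1)(k+1)} g^{-k-1} \, dz \wedge dt,
\]
where $h$ is regular at $w_0$.

On the open set where $\Psi$ is \'etale, Lemma~\ref{lem:hodge} shows that $\Psi^*\sigma$ lies in $F_k(Z')$ and has the same image as $\sigma'$ under $\varepsilon'$. Therefore their difference lies there in
\[
F_{k-1}(Z') \cdot F_1\DD_W \subseteq (g^{-k} \omega_W) \cdot F_1 \DD_W .
\]
Every section on the right is of the form $h_1 g^{-k-1} dz \wedge dt$, with $h_1$ in the ideal generated by $g$ and its first derivatives. This ideal vanishes on $L$. So
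\[
\Delta \, t^{-(NM-1)(k+1)} = h
\]
at a general point of $L$. Since $h$ is regular at $w_0$, comparison with \eqref{eq:jac} gives
\[
N^2 c \geq (NM - 1) \lfloor N \alpha \rfloor .
\]
Divide by $N^2$ and let $N$ tend to infinity.
\end{proof}

\begin{exam}
Let $f$ be weighted homogeneous of degree $M$, with positive integer weights $w_i$ and an isolated singularity at $0$. Take $F = f$, $\Phi_z(t) = (t^{w_1} z_1, \ldots, t^{w_n} z_n)$, and $z_0 = 0$. Then $c(\Phi, z_0) = \sum_i w_i = M \me_0(f)$. So the theorem is sharp.
\end{exam}

\begin{cor}\label{cor:jets}
Let $f \in \C[x]$ be nonconstant and $M \geq 1$. Let $\Phi$ be a family of arcs, $\gamma = \Phi_{z_0}$, and $P = \gamma(0)$. Suppose that
\[
f(\Phi_z(t)) \equiv f(P) \bmod t^M \text{ for every } z \quad \text{and} \quad \nabla f(\gamma(t)) \equiv 0 \bmod t^M .
\]
Then $c(\Phi, z_0) \geq M \me_P(f)$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:arcs} to
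\[
F(x,t) = f(x) - f(\gamma(t)) - \nabla f(\gamma(t)) \cdot (x - \gamma(t)),
\]
for which $F(-,0) = f - f(P)$.
\end{proof}

\begin{rem}
Here is the same statement in terms of jet schemes. Let $V$ be a subvariety of $(\C[t]/t^M)^n$ on which $f$ vanishes. If $V$ has a smooth point at which $\nabla f$ vanishes, and this jet is centered at $P$, then $V$ has codimension at least $M \me_P(f)$. Indeed, the lifts of the smooth points of $V$ to polynomials of degree at most $M$ form a family of arcs, and its codimension is at most that of $V$. Without the critical jet only the bound $M \lct(f)$ is available, and this never exceeds $M$.
\end{rem}

\begin{prop}\label{prop:hessian}
Let $f \in \C[x]$ be nonconstant. Let $E$ be a divisor over $\A^n$ with $\ord_E J > 0$ and let $P$ be any point of its center. Then, for every $0 \leq j \leq n$ with $I_j \neq 0$,
\begin{align}
A(E) + \ord_E I_j &\geq \Big(\me_P(f) + \frac{j}{2}\Big) \ord_E J, \label{eq:hess1} \\
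A(E) + \frac12 \ord_E I_j &\geq \Big(\me_P(f) + \frac{j}{4}\Big) \ord_E J. \label{eq:hess2}
\end{align}
\end{prop}
\begin{proof}
The second inequality is the average of the first one for $j$ and the first one for $0$. So we prove \eqref{eq:hess1}. Put $a = \ord_E J$, $b = \ord_E I_j$, and $R = \C[[t]]$.

The center of $E$ is irreducible and consists of critical points, so $f$ is constant on it. Let $\Phi$ be given by Lemma~\ref{lem:family} for $e = 2$ and the ideals $J$, $I_j$. By Theorem~\ref{thm:facts}(1) we can choose $z_0$ such that $\gamma = \Phi_{z_0}$ satisfies $\me_{\gamma(0)}(f) \geq \me_P(f)$. For every $z$ we have
\begin{equation}\label{eq:crit}
\nabla f(\Phi_z(t)) \equiv 0 \bmod t^{2a}.
\end{equation}
Thus $\frac{d}{dt} f(\Phi_z(t)) \equiv 0 \bmod t^{2a}$, and hence $f(\Phi_z(t)) \equiv f(P) \bmod t^{2a}$.

We enlarge the family to
\[
\Phi'_{(z,w)}(t) = \Phi_z(t) + t^a w, \qquad (z,w) \in S \times \A^n .
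\]
By Taylor's formula and \eqref{eq:crit}, we still have $f(\Phi'_{(z,w)}(t)) \equiv f(P) \bmod t^{2a}$. Let $T$ be the tangent module of $\Phi$ at $z_0$. The tangent module of $\Phi'$ at $(z_0, 0)$ is $T' = T + t^a R^n$. Corollary~\ref{cor:jets} gives
\begin{equation}\label{eq:Tprime}
\dim R^n/T' \geq 2a \, \me_P(f).
\end{equation}

Let $H_\gamma$ be the Hessian matrix along $\gamma$, and let $e_1 \leq \cdots \leq e_n \leq \infty$ be the orders of its elementary divisors. Then $e_1 + \cdots + e_j = 2b$. Differentiating \eqref{eq:crit} with respect to $z$ gives $H_\gamma T \subseteq t^{2a} R^n$. So $H_\gamma$ maps $T'/T$ onto $(t^a H_\gamma R^n + t^{2a} R^n)/t^{2a}R^n$, and
\[
\dim T'/T \geq \sum_{i=1}^n \max\{a - e_i, 0\} \geq ja - 2b .
\]
Since $\dim R^n/T = 2A(E)$, adding this to \eqref{eq:Tprime} yields
\[
2A(E) \geq 2a\, \me_P(f) + ja - 2b,
\]
which is \eqref{eq:hess1}.
\end{proof}

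Taking $j = 0$ we obtain:

\begin{cor}
If $P$ is a critical point of $f$ then $\me_P(f) \leq \lct_P(J)$.
\end{cor}

\section{Integration with an additive character}\label{sec:char}

\begin{lem}\label{lem:gauss}
Suppose that $K$ does not have characteristic $2$. Let $f \in \OO[x]$ and $\abs{\lambda} = q^m$ with $m \geq 2$. Put $M = \lfloor 2m/3 \rfloor$ and
\[
U = \{x \in \OO^n : \abs{J(x)} \leq \abs{2}^{-1} q^{-M}\}.
\]
Then
\[
\Big| \int_{\OO^n} \psi(\lambda f(x))\, dx \Big| \leq \sum_{j=0}^n q^{jM/4} \int_U \abs{I_j(x)}^{1/2} \, dx .
\]
\end{lem}
\begin{proof}
Put $r = \lceil m/3 \rceil = m - M$ and $\ell = m - 2r$. Then
\[
0 \leq \ell \leq r, \qquad 2\ell \leq M \leq 2r, \qquad M - \ell = r .
\]
For $x \in \OO^n$ let
\[
\Lambda_x = \{y \in \OO^n : H(x) y \in \varpi^{\ell} \OO^n\} \quad \text{and} \quad \theta(x) = \vol(\Lambda_x).
\]
Since $\ell \leq r$, these depend only on $x$ modulo $\varpi^r$. Putting $H(x)$ in Smith normal form, we find
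\[
\theta(x)^{-1} = \max_{0 \leq j \leq n} q^{j\ell} \abs{I_j(x)} .
\]
Because $\ell \leq M/2$, it is enough to show that, for every ball $B = x + \varpi^r \OO^n$,
\begin{equation}\label{eq:ball}
\Big| \int_B \psi(\lambda f) \Big| \leq \theta(x)^{-1/2} \vol(B \cap U).
\end{equation}

Fix $x$ and write $H$, $\Lambda$, $\theta$ for $H(x)$, $\Lambda_x$, $\theta(x)$. For $y \in \OO^n$ we have
\[
f(x + \varpi^r y) \equiv f(x) + \varpi^r \nabla f(x) \cdot y + \varpi^{2r} Q(y) \bmod \varpi^m,
\]
where $Q$ is a quadratic form over $\OO$ with $2Q(y) = y \cdot Hy$. Set
\[
\chi(y) = \psi\big(\lambda \varpi^r \nabla f(x) \cdot y + \lambda \varpi^{2r} Q(y)\big) \quad \text{and} \quad G = \int_{\OO^n} \chi(y) \, dy .
\]
The left side of \eqref{eq:ball} is $\abs{G} \vol(B)$. We have
\[
\chi(y + y') = \chi(y)\chi(y') \psi(\lambda \varpi^{2r} y' \cdot Hy).
\]
It follows that $\chi$ is a character on $\Lambda$ and that $\abs{G}^2 = \int_\Lambda \chi$. If this character is nontrivial then $G = 0$ and we are done. So assume that it is trivial. Then $\abs{G} = \theta^{1/2}$.

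If $y = 2y'$ lies in $\Lambda \cap 2\OO^n$ then $Q(y) = y' \cdot Hy \in \varpi^\ell \OO$, and hence $\psi(\lambda \varpi^r \nabla f(x) \cdot y) = 1$. The lattice dual to $\Lambda \cap 2\OO^n$ is $\varpi^{-\ell} H \OO^n + \frac12 \OO^n$. Therefore
\[
\nabla f(x) \in \varpi^r H \OO^n + \tfrac12 \varpi^M \OO^n .
\]
On the other hand, since $2r \geq M$,
\[
\nabla f(x + \varpi^r y) \equiv \nabla f(x) + \varpi^r H y \bmod \varpi^M .
\]
So the set of $y \in \OO^n$ with $x + \varpi^r y \in U$ is nonempty, and it is a union of cosets of $\Lambda$. Thus $\vol(B \cap U) \geq \theta \vol(B)$, and \eqref{eq:ball} follows.
\end{proof}

\begin{thm}\label{thm:decay}
Suppose that $K$ has characteristic $0$. Let $f \in K[x_1, \ldots, x_n]$ be nonconstant and let $\varphi$ be a Schwartz--Bruhat function on $K^n$. Suppose that $\alpha > 0$ and that $\me_P(f) \geq \alpha$ for every $P \in \supp(\varphi)$. Then there is a constant $C$ such that, for all $\abs{\lambda} > 1$,
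\[
\Big| \int_{K^n} \varphi(x) \psi(\lambda f(x)) \, dx \Big| \leq C \abs{\lambda}^{-2\alpha/3} (\log \abs{\lambda})^{n-1}.
\]
\end{thm}
\begin{proof}
Write $\varphi$ as a linear combination of characteristic functions of disjoint balls. After an affine change of variables and multiplication of $f$ by a constant, we may assume that $\varphi$ is the characteristic function of $\OO^n$ and that $f \in \OO[x]$. We may also assume that $\abs{\lambda} = q^m$ is large.

By \eqref{eq:hess2}, for each $j$ with $I_j \neq 0$, the hypothesis of Lemma~\ref{lem:volume} holds for
\[
\ga = J, \qquad \gb = I_j, \qquad \beta = \alpha + j/4 .
\]
So, in the notation of Lemma~\ref{lem:gauss},
\begin{equation}\label{eq:term}
q^{jM/4} \int_U \abs{I_j(x)}^{1/2} \, dx \leq C' q^{jM/4} M^{n-1} q^{-(\alpha + j/4)M} = C' M^{n-1} q^{-\alpha M}
\end{equation}
for a constant $C'$, into which the factor $\abs{2}^{-1}$ has been absorbed. Summing over $j$ gives the theorem.
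\end{proof}

\begin{thm}\label{thm:uniform}
Let $f \in \Z[x_1, \ldots, x_n]$ be nonconstant. Suppose that $\alpha > 0$ and that $\me_P(f) \geq \alpha$ for every $P \in \C^n$. Then there is a constant $C$ such that
\[
\Big| \int_{\OO^n} \psi(\lambda f(x)) \, dx \Big| \leq C m^{n-1} q^{-\lfloor 2m/3 \rfloor \alpha}
\]
whenever $\abs{\lambda} = q^m$, $m \geq 2$, and $K$ is either one of the fields $\mathbb{Q}_p$ or any local field of sufficiently large residue characteristic.
\end{thm}
\begin{proof}
Now \eqref{eq:hess2} holds, with $\alpha$ in place of $\me_P(f)$, for every divisor over $\A^n$. If the residue characteristic is large then $\abs{2} = 1$ and, by the second part of Lemma~\ref{lem:volume}, the constant in \eqref{eq:term} does not depend on $K$. The finitely many remaining fields $\mathbb{Q}_p$ are covered by Theorem~\ref{thm:decay}.
\end{proof}

\begin{rem}\label{rem:loss}
The constant $\frac23$ cannot be improved by a better estimate of the right side of Lemma~\ref{lem:gauss}. For $f = x_1^d + \cdots + x_n^d$ we have $\me = n/d$, while the term $j = 0$ has exponent $\frac23 \cdot \frac{n}{d-1}$, and the ratio tends to $\frac23$ as $d$ grows.

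One would like to use larger balls. On them the phase has degree at least $3$, and a ball can then contribute to the integral without containing a nearly critical point. For instance, $y_1 + y_1^2 y_2$ has no critical point, yet its exponential sum over $\mathbb{F}_q^2$ equals $q$. Theorem~\ref{thm:arcs} needs a critical arc and says nothing about such balls.
\end{rem}

\section{The distribution $\abs{f}^s$}\label{sec:dist}

In this section $K$ has characteristic $0$ and $f \in K[x]$ is nonconstant. For a Schwartz--Bruhat function $\varphi$ and a character $\chi$ of $\OO^\times$, Igusa's zeta function is
\[
Z_\varphi(s, \chi) = \int_{K^n} \varphi(x) \, \chi(\ac f(x)) \abs{f(x)}^s \, dx,
\]
where $\ac(y) = y \varpi^{-\ord y}$. It is a rational function of $q^{-s}$. The smooth points of the hypersurface contribute the factor $(1 - q^{s+1})^{-1}$ when $\chi = 1$. Accordingly, the \emph{nontrivial poles} are the poles of $(1 - q^{s+1}) Z_\varphi(s, 1)$ and those of $Z_\varphi(s, \chi)$ for $\chi \neq 1$. The strong monodromy conjecture predicts that none of them has real part greater than $-\me$.

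\begin{thm}\label{thm:poles}
Suppose that $\alpha > 0$ and that $\me_P(f) \geq \alpha$ for every $P \in \supp(\varphi)$ with $f(P) = 0$. Then every nontrivial pole $s_0$ satisfies
\[
\re(s_0) \leq -\tfrac23 \alpha .
\]
\end{thm}
\begin{proof}
The polynomial $f$ has finitely many critical values. Multiplying $\varphi$ by the characteristic function of $\{\abs{f} \leq \delta\}$ changes $Z_\varphi(s,\chi)$ by an entire function. So we may assume that every critical point in $\supp(\varphi)$ lies on $f = 0$, and Theorem~\ref{thm:decay} applies.

Fix $\kappa < \frac23\alpha$. Let $\phi$ be a Schwartz--Bruhat function on $K$ with integral $0$. Its Fourier transform $\hat\phi$ has compact support that avoids $0$. By Fourier inversion and Theorem~\ref{thm:decay},
\begin{equation}\label{eq:test}
\int_{K^n} \varphi(x) \, \phi(\varpi^{-k} f(x)) \, dx = \int_K \hat\phi(\lambda) E_\varphi(-\varpi^{-k} \lambda) \, d\lambda = O(q^{-k\kappa})
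\end{equation}
as $k$ tends to infinity. The left side vanishes for $k \ll 0$.

For $\chi \neq 1$, take $\phi$ to be $\chi$ on $\OO^\times$ and $0$ elsewhere. For $\chi = 1$, take $\phi = 1_{\OO^\times} - q\, 1_{\varpi\OO^\times}$. Multiplying the left side of \eqref{eq:test} by $q^{-ks}$ and summing over $k \in \Z$ gives $Z_\varphi(s,\chi)$ in the first case and $(1 - q^{s+1}) Z_\varphi(s,1)$ in the second. By \eqref{eq:test}, these series converge for $\re(s) > -\kappa$.
\end{proof}

\begin{cor}
Let $f \in \OO[x]$ and let $N_m$ be the number of zeros of $f$ in $(\OO/\varpi^m)^n$. Suppose that $\alpha > \frac32$ and that $\me_P(f) \geq \alpha$ for every zero $P \in \OO^n$ of $f$. Then there is a constant $\rho$ such that, for every $\epsilon > 0$,
\[
q^{-m(n-1)} N_m = \rho + O\big(q^{-m(\frac23\alpha - 1 - \epsilon)}\big).
\]
\end{cor}
\begin{proof}
Apply \eqref{eq:test} with $\phi = 1_{\OO} - q\, 1_{\varpi\OO}$ and with $\varphi$ the characteristic function of $\{x \in \OO^n : \abs{f(x)} \leq \delta\}$, for a small $\delta$. This shows that consecutive terms of the sequence $q^{-m(n-1)}N_m$ differ by $O(q^{-m(\kappa - 1)})$ for every $\kappa < \frac23\alpha$.
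\end{proof}

\section{General members of a product of ideals}\label{sec:general}

Theorem~\ref{thm:arcs} loses nothing. When the arcs can be handled without Lemma~\ref{lem:gauss}, it therefore gives the conjectured exponent. We show this for a class of polynomials whose singularities may be arbitrarily complicated.

\begin{prop}\label{prop:product}
Let $\gb, \gc \subseteq \C[x]$ be nonzero ideals, both vanishing at $P$. Then $\me_P(f) \leq \lct_P(\gb\gc)$ for every nonzero $f \in \gb\gc$.
\end{prop}
\begin{proof}
Write $f = \sum_i b_i c_i$ with $b_i \in \gb$ and $c_i \in \gc$. Let $E$ be a divisor with center $\{P\}$. Let $\Phi$ be given by Lemma~\ref{lem:family} for $e = 1$ and the ideals $\gb$, $\gc$, and let $\gamma$ be any arc of this family. Put
\[
F(x,t) = \sum_i \big(b_i(x) - b_i(\gamma(t))\big)\big(c_i(x) - c_i(\gamma(t))\big).
\]
Then $F(-,0) = f$, and the hypotheses of Theorem~\ref{thm:arcs} hold with $M = \ord_E \gb + \ord_E \gc$. Hence $A(E) \geq \me_P(f) \ord_E(\gb\gc)$.
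\end{proof}

\begin{thm}
Suppose that $K$ has characteristic $0$. Let $\gb, \gc \subseteq K[x]$ be nonzero ideals, both vanishing at $P \in K^n$. Let $f$ be a general $K$-linear combination of a set of generators of $\gb\gc$. If $\varphi$ is supported in a sufficiently small neighborhood of $P$ then every nontrivial pole has real part at most $-\me_P(f)$, and
\[
E_\varphi(\lambda) \ll \abs{\lambda}^{-\me_P(f)} (\log\abs{\lambda})^{n-1}.
\]
\end{thm}
\begin{proof}
Let $\pi : Y \fun \A^n$ be a log resolution of $\gb\gc$ that is an isomorphism outside the zero locus of $\gb\gc$. Write $\gb\gc\,\OO_Y = \OO_Y(-\sum_i N_i E_i)$. By Bertini's theorem, the divisor of $f \circ \pi$ is $D + \sum_i N_i E_i$, where $D$ is smooth, has no component in common with $\sum_i E_i$, and has normal crossings with it.

Compute $Z_\varphi(s,\chi)$ in charts on $Y$. On a chart meeting $D$ we may choose coordinates in which $f \circ \pi$ is $y_1$ times a monomial in the other coordinates, with $D = \{y_1 = 0\}$. The integral over $y_1$ vanishes if $\chi \neq 1$, and is an entire function divided by $1 - q^{s+1}$ if $\chi = 1$. So the real part of each nontrivial pole is $-A(E_i)/N_i$ for some $E_i$ whose center contains $P$. By Proposition~\ref{prop:product},
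\[
A(E_i)/N_i \geq \lct_P(\gb\gc) \geq \me_P(f).
\]

All critical points of $f$ near $P$ lie on $f = 0$. In this situation Igusa's asymptotic expansion \cite[Corollary~1.4.5]{Den} writes $E_\varphi(\lambda)$, for large $\abs{\lambda}$, as a finite linear combination of functions $\chi(\ac \lambda) \abs{\lambda}^{s_0} (\log\abs{\lambda})^{i}$, where $s_0$ is a nontrivial pole and $i \leq n-1$. The estimate follows.
\end{proof}

\section{Some technicalities}

Let $X$ be a smooth complex variety of dimension $d$ and $Z$ a reduced divisor on it. Let $\mu : Y \fun X$ be a log resolution that is an isomorphism over $X \smallsetminus Z$, and let $E$ be the reduced total transform of $Z$. We write $F_\bullet \DD_X$ for the order filtration. The next lemma is implicit in \cite{MP19}. We give the construction because we need its compatibility with pullback.

\begin{lem}\label{lem:hodge}
For every $k \geq 0$ there is an exact sequence
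\[
0 \fun F_{k-1}(Z) \cdot F_1\DD_X \fun F_k(Z) \overset{\varepsilon}{\fun} R^k\mu_* \Omega^{d-k}_Y(\log E) \fun 0 .
\]
Suppose that $\Psi : W \fun X$ is \'etale. Let $Y' \fun W$ be a log resolution of $Z' = \Psi^{-1}(Z)$ as above, with corresponding map $\varepsilon'$, such that $\Psi$ lifts to $\tilde\Psi : Y' \fun Y$. Then $\Psi^*$ maps $F_k(Z)$ into $F_k(Z')$, and $\varepsilon' \circ \Psi^* = \tilde\Psi^* \circ \varepsilon$.
\end{lem}
\begin{proof}
Let $C_k$ be the subcomplex
\[
\Omega_Y^{d-k}(\log E) \fun \Omega_Y^{d-k+1}(\log E) \otimes \mu^* F_1\DD_X \fun \cdots \fun \Omega^d_Y(\log E) \otimes \mu^* F_k\DD_X
\]
of the logarithmic de Rham complex of $\mu^*\DD_X$, placed in degrees $-k, \ldots, 0$. We use the following consequence of Saito's strictness theorem \cite[\S\S9--12]{MP19}: we have $R^i\mu_* C_k = 0$ for $i \neq 0$, and restriction to $X \smallsetminus Z$ identifies $R^0\mu_* C_k$ with $F_k(Z)$, compatibly with the right action of $\DD_X$. Define $\varepsilon$ by applying $R^0\mu_*$ to the projection of $C_k$ onto its first term,
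\[
C_k \fun \Omega_Y^{d-k}(\log E)[k].
\]
This projection factors through $\gr_k C = C_k/C_{k-1}$, and $R\mu_* \gr_k C$ is the sheaf $\gr_k = F_k(Z)/F_{k-1}(Z)$.

The right action of vector fields makes $\gr_{k-i} C \otimes \mu^* \bigwedge^i T_X$, for $i \geq 0$, into a double complex. Its row in degree $u$ is $\Omega^{d+u}_Y(\log E)$ tensored with the pullback of the strand of degree $k+u$ of the Koszul complex of $\Sym T_X$. This strand is exact unless $k + u = 0$. So the projection induces a quasi-isomorphism from the total complex to $\Omega_Y^{d-k}(\log E)[k]$. Apply $R\mu_*$ and the projection formula. We find that $R\mu_*\Omega_Y^{d-k}(\log E)[k]$ is isomorphic to the complex
\[
\cdots \fun \gr_{k-2} \otimes {\textstyle\bigwedge^2} T_X \fun \gr_{k-1} \otimes T_X \fun \gr_k .
\]
Taking cohomology in degree $0$ gives the exact sequence.

If $\Psi$ is \'etale then $\Psi^*\DD_X = \DD_W$. Pullback of logarithmic forms then defines a morphism from $\tilde\Psi^{-1} C_k$ to the corresponding complex on $Y'$. It commutes with the projections onto the first terms, and over $W \smallsetminus Z'$ it induces the ordinary pullback of top forms. This proves the second claim.
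\end{proof}

The last lemma is the usual estimate of a $p$-adic integral on a resolution; compare \cite[\S3]{Den}.

\begin{lem}\label{lem:volume}
Suppose that $K$ has characteristic $0$. Let $\ga, \gb \subseteq K[x]$ be nonzero ideals with chosen generators, and let $\beta > 0$. Suppose that
\[
A(E) + \tfrac12 \ord_E \gb \geq \beta \ord_E \ga
\]
for every divisor $E$ over $\A^n_\C$ whose center meets $\OO^n$. Then there is a constant $C$ such that, for all $M \geq 1$,
\[
\int_{\{x \in \OO^n : \, \abs{\ga(x)} \leq q^{-M}\}} \abs{\gb(x)}^{1/2} \, dx \leq C M^{n-1} q^{-\beta M}.
\]
If the generators have integer coefficients and the hypothesis holds for every divisor over $\A^n_\C$, then this estimate holds with a single constant $C$ for all local fields of sufficiently large residue characteristic.
\end{lem}
\begin{proof}
Take a log resolution $\pi : Y \fun \A^n$ of $\ga\gb$ over $K$. Cover the compact set $\pi^{-1}(\OO^n) \subseteq Y(K)$ by finitely many charts with coordinates $y_1, \ldots, y_n \in \OO$, on each of which, up to positive constants,
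\[
\abs{\pi^* dx} = \prod_{i=1}^l \abs{y_i}^{A_i - 1} \abs{dy}, \qquad \abs{\ga} = \prod_{i=1}^l \abs{y_i}^{a_i}, \qquad \abs{\gb} = \prod_{i=1}^l \abs{y_i}^{b_i}.
\]
Here $l \leq n$, the divisors $y_i = 0$ pass through a point of $\pi^{-1}(\OO^n)$, and $A_i$, $a_i$, $b_i$ are their log discrepancies and their orders on $\ga$ and $\gb$. So $A_i + b_i/2 \geq \beta a_i$. Up to a constant factor, the contribution of such a chart is at most
\begin{equation}\label{eq:sum}
\sum_{k} q^{-\sum_i k_i (A_i + b_i/2)},
\end{equation}
where $k$ runs over the $l$-tuples of nonnegative integers with $\sum_i a_i k_i \geq M - M_0$, for a constant $M_0$.

Each index with $a_i = 0$ contributes a factor at most $2$. For the other indices, the equation $\sum_i a_i k_i = L$ has at most $(L+1)^{n-1}$ solutions, and each of them gives a term at most $q^{-\beta L}$. Summing over $L \geq M - M_0$ proves the first claim. If $M_0 = 0$ then, since $q \geq 2$, the constant in the resulting bound for \eqref{eq:sum} depends only on $n$ and $\beta$.

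For the second claim, take $\pi$ over $\mathbb{Q}$ and spread it out over $\Z[1/N]$ for a suitable $N$. If the residue characteristic does not divide $N$ then the residue classes of $Y(\OO)$ serve as charts, all the constants are $1$, and $M_0 = 0$. A class that lies on exactly $l$ geometric components of the divisor, all of them rational over the residue field, contributes at most $q^{-(n-l)}$ times \eqref{eq:sum}. We may arrange that every class is of this kind, by choosing $\pi$ such that the irreducible components of the divisor over $\mathbb{Q}$ are smooth. There are $O(q^{n-l})$ such classes, with a constant that depends only on $\pi$. This gives the uniform bound.
\end{proof}

\end{document}
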